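# Weighted Vertex Deletion on Minor-Free and Induced-Minor-Free Graphs: Approximation Schemes Beyond Bidimensionality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic quasipolynomial-time approximation schemes (QPTASes) for vertex-weighted problems to which neither Baker's technique nor bidimensionality applies. On every class excluding a fixed minor, we obtain QPTASes for weighted Odd Cycle Transversal, weighted Node Multiway Cut and, more generally, vertex deletion for unique label cover. The same tool gives a QPTAS for Node-Weighted Steiner Tree. To our knowledge, only constant-factor approximations were known for these problems, even on planar graphs.

On every class excluding a fixed induced minor, including string graphs, we obtain a QPTAS for minimum-weight deletion to any hereditary MSO-definable class of bounded treewidth. This extends the scheme of Lokshtanov, Panolan, Saurabh, Xue and Zehavi from unit weights to arbitrary weights.

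Our main structural result is a covering theorem. Every weighted minor-free graph has a polynomial-size list of balanced separators with the following property. For every nonempty vertex set $S$, some listed separator consists of a set of weight at most $\eta\,w(S)$ and a constant number of paths that contain only $O(\log n/\eta)$ vertices of $S$.

## 1 Introduction

Two methods account for most approximation schemes for vertex problems on planar graphs. Baker's layering [5] handles local constraints. Bidimensionality [14, 17] handles global constraints, provided that a small solution forces small treewidth. Lokshtanov, Panolan, Saurabh, Xue and Zehavi [23] recently took the second method well beyond planarity. They gave a QPTAS for unweighted deletion to hereditary classes of bounded treewidth on graphs excluding an induced minor.

Such schemes find a separator much smaller than the optimum and add it to the solution. This can fail in two ways. With vertex weights, a separator with few vertices can be arbitrarily expensive. For problems such as Odd Cycle Transversal, a small separator need not exist at all, since a large grid has optimum zero.

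These obstacles are already serious on planar graphs. Goemans and Williamson [20] gave constant-factor approximations for weighted Odd Cycle Transversal there, and Demaine, Hajiaghayi and Klein [15] did so for Node-Weighted Steiner Tree. The best ratio we know for either problem is $2.4$ [8]. We address both obstacles.

**The problems.** Each input contains a graph $G$ with $n$ vertices and weights $w:V(G)\to\mathbb Q_{\ge0}\cup\{\infty\}$.

> **Unique Label Deletion**
>
> **Input:** An alphabet $\Sigma$, a list $\Lambda_v\subseteq\Sigma$ for each vertex, and permutations $\pi_{uv}=\pi_{vu}^{-1}$ of $\Sigma$ for each edge.
>
> **Output:** A minimum-weight set $S$ such that $G-S$ has a *valid labeling*: a map $\sigma$ with $\sigma(v)\in\Lambda_v$ for all its vertices and $\sigma(v)=\pi_{uv}(\sigma(u))$ for all its edges.

Odd Cycle Transversal is the case of two labels that every edge swaps. Node Multiway Cut uses identity permutations and one label per terminal. Group Feedback Vertex Set for an explicitly given group is another special case. The edge-deletion versions follow by subdividing every edge and giving the original vertices infinite weight.

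The second problem is the weighted form of the framework of [23]. Here $t$ is a fixed integer and $\phi$ is a fixed monadic second-order (MSO) sentence. We call $\phi$ *hereditary* if its models are closed under taking induced subgraphs.

> **Weighted $(t,\phi)$-Deletion**
>
> **Output:** A minimum-weight set $S$ such that $\mathbf{tw}(G-S)\le t$ and $G-S$ satisfies $\phi$.

In the third problem, **Node-Weighted Steiner Tree**, we seek a minimum-weight set $S$ such that all given terminals lie in one component of $G[S]$.

**Our results.** Write $\mathcal G_H$ for the class of graphs with no induced minor isomorphic to $H$. All our algorithms are deterministic.

**Theorem 1.** *Unique Label Deletion on $K_h$-minor-free graphs has a $(1+\varepsilon)$-approximation running in time $(n|\Sigma|)^{O(h^4\log^3n/\varepsilon)}$.*

**Theorem 2.** *For every fixed $H$, $t$ and hereditary $\phi$, Weighted $(t,\phi)$-Deletion on $\mathcal G_H$ has a $(1+\varepsilon)$-approximation running in time $n^{(\log n/\varepsilon)^{O(1)}}$.*

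**Theorem 3.** *Node-Weighted Steiner Tree on $K_h$-minor-free graphs has a $(1+\varepsilon)$-approximation running in time $n^{O(h^2\log^3n/\varepsilon)}$.*

In particular, none of these problems is APX-hard on the stated classes, unless NP has quasipolynomial-time algorithms. Theorem 2 applies to string graphs and needs no representation. We do not obtain polynomial running time, and we leave the existence of PTASes open.

| Vertex-weighted problem | Earlier ratio known to us | Class for our QPTAS |
|---|---|---|
| Odd Cycle Transversal | $2.4$ on planar graphs [8] | minor-free |
| Node Multiway Cut | $2$ on all graphs [19] | minor-free |
| Steiner Tree | $2.4$ on planar graphs [8]; $O(1)$ on minor-free graphs [15] | minor-free |
| Feedback Vertex Set | PTAS for bounded genus [11]; $2$ on all graphs [4] | induced-minor-free |
| Deletion to treewidth $t\ge2$ | $O(1)$ on all graphs [26] | induced-minor-free |

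Theorems 1 and 3 cannot be expected to extend to $\mathcal G_H$. Unique Label Deletion on complete graphs encodes Vertex Cover on arbitrary graphs: give all vertices the list $\{0\}$, swap $0$ and $1$ on the edges of the encoded graph, and use the identity elsewhere. Steiner Tree on split graphs encodes Set Cover.

### 1.1 Related work on approximation algorithms

**Edge weights.** Planar graphs admit PTASes for edge-weighted Steiner Tree [10] and edge Multiway Cut [7]. Embeddings into graphs of small treewidth give QPTASes for metric problems on minor-free graphs [12]. These methods reroute solutions along short detours. With vertex weights, even entering a neighboring vertex can cost far more than the optimum.

**Induced minors.** Besides [23], the closest result is the QPTAS of Bonnet and Chang [9] for Maximum Weight Independent Set, which also yields one for weighted Vertex Cover. Guessing a sample of the solution, as we do in Section 5, is common to their work and to that of Adamaszek and Wiese [28].

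**Earlier ideas that we use.** Lemma 4.1 is a weighted form of the separator argument of Plotkin, Rao and Smith [25], which builds on Alon, Seymour and Thomas [1]. Separators with a cheap part and a few expensive elements go back to Arora et al. [2]. Guessing the few solution vertices in an otherwise contractible set is the basis of the subexponential algorithms in [6, 24]. Lemma 3.3 is due to Korhonen and Lokshtanov [21], in the formulation of [27]. We do not use the flawed decomposition on which part of [21] relied (see [13]). The edge count in Lemma 5.2 adapts an argument from [23].

**Organization.** Section 2 outlines the proofs, and Section 3 collects the tools. Sections 4 and 5 prove our two separator theorems. Section 6 gives a dynamic program, and Section 7 derives Theorems 1–3.

## 2 Technical overview

All three schemes recurse on balanced separators. At each level we may add weight $\eta\,w(S)$ to an optimum $S$, where $\eta\approx\varepsilon/\log n$, and we may make polylogarithmically many guesses.

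### 2.1 Covering all solutions by a list of separators

Consider Odd Cycle Transversal. An undeleted path is harmless in a separator, however long it is, because one bit determines its coloring. So we want a separator $X\cup T$ in which $X$ is cheap and $T$ consists of a few paths containing few vertices of $S$. We then delete $X$, guess $T\cap S$, and guess the colors of the remaining subpaths.

If $S$ were known, we could give its vertices length one and all others length zero. Either short paths extend a clique minor, or distances are large and ball growing finds a cheap cut. This produces $X$ and $T$.

The key observation is that the argument works for every *fractional* candidate $x\ge0$ with $\sum_vw(v)x(v)=w(S)$, and that its guarantee on $x(T)$ is linear in $x$. Multiplicative weights therefore produce one list that serves every $S$. Exchanging the roles of $x$ and $w$ gives cheap paths and a set $X$ that meets $S$ rarely, which is what Steiner Tree needs.

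### 2.2 Branching on flows

In a dense graph, paths may cross without sharing vertices, so the clique-minor argument fails. For Theorem 2, we give each vertex the smaller of two capacities: one for deleting it and one for remembering it in a dynamic program. We obtain either a useful separator or a flow respecting these capacities.

In an induced-minor-free graph, two random flow paths touch with constant probability. Their parts outside $S$ rarely touch, because $G-S$ has bounded treewidth. Hence $S$ is responsible for most contacts. We use this to guess a heavy set that lies almost entirely in $S$. After polylogarithmically many such deletions, a separator must appear.

## 3 Preliminaries

**Basic notions.** Throughout, $n\ge2$ is the order of the input graph. Subroutines run on induced subgraphs, but their bounds are stated in terms of $n$. Logarithms are binary, and $J=\lfloor\log n\rfloor+1$. For a function $f$ on vertices, $f(X)=\sum_{v\in X}f(v)$.

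We identify a path, possibly of one vertex, with its vertex set. Two sets *touch* if they intersect or are joined by an edge. A set $Z$ is a *balanced separator* of $G$ if every component of $G-Z$ has at most $|V(G)|/2$ vertices.

**Weights.** In all three problems, solutions can be recognized in polynomial time, and supersets of solutions are solutions.

**Lemma 3.1.** *We may assume that $1/n\le\varepsilon\le1$ and that all weights are integers between $1$ and $6n^3$.*

*Proof.* If $\varepsilon<1/n$, try all vertex sets. If the optimum is zero, take all vertices of weight zero. Otherwise guess the largest weight $\mu$ in an optimum $S$ of finite weight, and put
$$w'(v)=\min\{\lfloor nw(v)/(\varepsilon\mu)\rfloor+1,\ \lceil5n^2/\varepsilon\rceil\}.$$
Then $w'(S)\le(1+\varepsilon)nw(S)/(\varepsilon\mu)\le2n^2/\varepsilon$. A solution $R$ with $w'(R)\le(1+\varepsilon)w'(S)$ contains no vertex whose weight was capped. Hence $w(R)\le\varepsilon\mu w'(R)/n\le(1+\varepsilon)^2w(S)$. Rescaling $\varepsilon$ completes the proof. ∎

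**Flows.** A *flow* is a probability distribution on paths whose first and last vertices are independent and identically distributed. Its *load* at $v$ is the probability that the path contains $v$.

**Lemma 3.2** ([16, 22])**.** *Given $G$ and capacities $c:V(G)\to\mathbb Q_{>0}$, one can find in polynomial time either a balanced separator $Z$ with $c(Z)=O(\log n)$, or a flow on polynomially many paths with load at most $c(v)$ at every $v$.*

*Proof.* Apply the approximate max-flow min-cut theorem for vertex capacities to $G[C]$. In polynomial time, it gives either such a flow with ends uniform in $C$, or a partition $(A,Y,B)$ of $C$ with no $A$–$B$ edge, $|A|\le|B|$, $A\cup Y\ne\emptyset$, and
$$c(Y)=O(\log n)\cdot|A\cup Y|\,|B\cup Y|/|C|^2.$$
Start with $C=V(G)$. While $|C|>|V(G)|/2$ and no flow is found, add $Y$ to $Z$ and replace $C$ by $B$. The sets $A\cup Y$ are disjoint, so the costs sum to $O(\log n)$. ∎

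**Lemma 3.3** ([21])**.** *For each $H$ there is $\kappa\in(0,1]$ such that, for every flow in a graph of $\mathcal G_H$, two independent random paths touch with probability at least $\kappa$.*

*Proof.* Replacing $H$ by a subdivided clique that contains it as an induced minor, we may assume that $H$ has no isolated vertices. Subdivide each edge of $H$ twice. Map the vertices of the resulting graph to independent random endpoints, and map each edge to a flow path conditioned on its two ends. Disjoint edges receive independent flow paths. If the touching probability is below $\kappa=2/(9|E(H)|^2)$, then in some outcome no two disjoint edges receive touching paths.

For $a\in V(H)$, let $X_a$ be the union of the paths at $a$. These sets are connected and pairwise non-touching. The middle path of an edge $ab$ meets $X_a$ and $X_b$, and touches no other $X_c$ and no other middle path. Add the interior of a minimal $X_a$–$X_b$ subpath of it to $X_a$. Doing so for every edge gives an induced minor model of $H$, a contradiction. ∎

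**Boundaried graphs.** Two graphs with a common boundary $L$ are *equivalent* if, after gluing any graph along $L$, the results agree both on $\phi$ and on having treewidth at most $t$.

**Lemma 3.4** ([23, proof of Lemma 5.1])**.** *For fixed $t$ and $\phi$, a graph with boundary $L$ and treewidth at most $t$ can be replaced in polynomial time by an equivalent graph with $O(|L|+1)$ vertices and edges.*

## 4 Separator covering theorem

**Theorem 4.** *Let $G$ be $K_h$-minor-free and let $0<\eta\le1$. In polynomial time, one can compute a list of pairs $(X,T)$ of disjoint sets, where $T$ is a union of at most $h^2$ paths and $X\cup T$ is a balanced separator. For a number $b=O(h^2\log n/\eta)$ and every nonempty $S\subseteq V(G)$:*

1. *some pair satisfies $w(X)\le\eta\,w(S)$ and $|T\cap S|\le b$;*
2. *some pair satisfies $w(T)\le\eta\,w(S)$ and $|X\cap S|\le b$.*

### 4.1 A separator for given lengths and costs

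Put $\gamma=1+2\lceil\ln(n+1)\rceil$.

**Lemma 4.1.** *Let $G$ be $K_h$-minor-free, let $\ell,c:V(G)\to\mathbb Q_{>0}$, and let $g>0$. Write $\Gamma=\sum_vc(v)\ell(v)$. In polynomial time, one can find disjoint sets $X,T$ such that $X\cup T$ is a balanced separator, $c(X)\le\gamma\Gamma/g$, and $T$ is a union of at most $h^2$ paths $P$, each with $\ell(P)\le4g$.*

*Proof.* Start with $X=\{v:\ell(v)>g\}$, which costs at most $\Gamma/g$. We maintain disjoint, connected, pairwise adjacent sets $T_1,\dots,T_k$, with $k=0$ initially. Let $T$ be their union.

Suppose that $G-X-T$ has a component $C$ with more than $|V(G)|/2$ vertices. Discard every $T_i$ with no neighbor in $C$; the set $C$ remains a component. Let $d(u,v)$ be the minimum of $\ell(P)$ over $u$–$v$ paths in $G[C]$. There are two cases.

*Case 1: all distances in $C$ are at most $4g$.* Choose a root in $C$ and join it by a shortest path to a neighbor of each $T_i$. Let $T_{k+1}$ consist of the root and these paths. The sets now form a $K_{k+1}$ minor, so $k+1<h$. Thus $T$ is always a union of at most $h^2$ paths of length at most $4g$.

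*Case 2: $d(a,a')>4g$ for some $a,a'\in C$.* The balls of radius $2g$ around $a$ and $a'$ are disjoint. By symmetry, assume that the one around $a$ has at most $|V(G)|/2$ vertices. For $0<r\le g$, define subsets of this ball by
$$A_r=\{v:d(a,v)<r\},\qquad Z_r=\{v:d(a,v)-\ell(v)<r\le d(a,v)\}.$$
Then $a\in A_r\cup Z_r$, and every neighbor of $A_r$ in $C\setminus A_r$ lies in $Z_r$.

We choose $r$ by region growing [18]. Put $F(r)=\Gamma/n+\int_0^rc(Z_s)\,ds$. We have
$$F(r)\le\Gamma/n+\sum_{v\in A_r\cup Z_r}c(v)\ell(v).$$
Hence $\ln F$ increases by at most $\ln(n+1)$ on $[0,g]$, and some $r$ satisfies $c(Z_r)\le F(r)\ln(n+1)/g$. It suffices to test $g$ and the values at which $Z_r$ changes. Add $Z_r$ to $X$.

After either step, all components outside the old $C$ together have fewer than $|V(G)|/2$ vertices. So the next large component, if there is one, is a proper subset of $C$. The process therefore stops within $n$ steps, with a balanced separator.

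In Case 2, the next large component avoids $A_r\cup Z_r$. These sets are thus disjoint over all steps, and
$$c(X)\le\Gamma/g+(\Gamma+n\cdot\Gamma/n)\ln(n+1)/g\le\gamma\Gamma/g.\qquad∎$$

### 4.2 From fractional sets to all sets

The next lemma is an application of multiplicative weights [3].

**Lemma 4.2.** *Let $W$ be a positive integer. Suppose an oracle, given $x:V(G)\to\mathbb Q_{>0}$ with $\sum_vw(v)x(v)=W$, returns a set $Y$ with $x(Y)\le b_0$. With $R=\lceil W\log n\rceil$ calls, one can obtain answers $Y_1,\dots,Y_R$ such that every $S$ with $w(S)\le W$ satisfies $|Y_i\cap S|\le2b_0+1$ for some $i$.*

*Proof.* Start with $y(v)=1$ for every vertex, and write $\Phi=y(V(G))$. In each round, query
$$x(v)=\frac{W\,y(v)}{w(v)\,\Phi}.$$
Then multiply $y(v)$ by $1+1/w(v)$ for each $v$ in the answer $Y$. This increases $\Phi$ by $\Phi\,x(Y)/W\le\Phi b_0/W$.

Suppose $v$ lies in $k_v$ of the answers. Since $(1+1/w(v))^{w(v)}\ge2$, at the end we have
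$$2^{k_v/w(v)}\le y(v)\le n\,e^{Rb_0/W}.$$
Thus $k_v\le w(v)(\log n+2Rb_0/W)$. Summing over $v\in S$ gives
$$\sum_{i=1}^R|Y_i\cap S|\le W\log n+2Rb_0\le R(2b_0+1).\qquad∎$$

### 4.3 Putting everything together

*Proof of Theorem 4.* Put $b_0=4h^2\gamma/\eta$ and $b=2b_0+1$. For each integer $W$ from $1$ to $w(V(G))$, run Lemma 4.2 with each of the following two oracles, and list every pair $(X,T)$ they compute. In both oracles, $\Gamma=W$.

The first oracle applies Lemma 4.1 with $\ell=x$, $c=w$ and $g=\gamma/\eta$. It obtains $w(X)\le\eta W$ and $x(T)\le b_0$, and answers $T$.

The second applies Lemma 4.1 with $\ell=w$, $c=x$ and $g=\eta W/(4h^2)$. It obtains $w(T)\le\eta W$ and $x(X)\le b_0$, and answers $X$.

The two runs with $W=w(S)$ give statements 1 and 2. By Lemma 3.1, the number of calls and the bit lengths of all numbers are polynomial. ∎

## 5 Weighted branching theorem

In this section, constants may depend on $H$ and $t$. A *modulator* is a set $S$ with $\mathbf{tw}(G-S)\le t$.

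**Theorem 5.** *Given $G\in\mathcal G_H$ and $0<\eta\le1$, one can compute in time $n^{(\log n/\eta)^{O(1)}}$ a list of pairs $(X,B)$ of disjoint sets such that:*

1. *each $X\cup B$ is a balanced separator, and $|B|\le(\log n/\eta)^{O(1)}$;*
2. *for every nonempty modulator $S$, some pair satisfies $w(X\setminus S)\le\eta\,w(S)$.*

Fix positive integers $W$ and $q\ge2$. With $\kappa$ from Lemma 3.3, set
$$\theta=\frac{\kappa}{8q},\quad\rho=\frac{\kappa^2}{256q^2},\quad\alpha=\frac{\rho\theta}{4q},\quad r=\left\lceil\frac{40(t+1)}{\alpha}\right\rceil,\quad m=8(t+1)qr^2.$$
Thus $1/\alpha$ and $r$ are $O(q^4)$, and $m=O(q^9)$. Define capacities
$$c(v)=\min\{q\,w(v)/W,\ 1/m\}.$$

### 5.1 Branching on a flow

Suppose we have a flow of polynomial support with loads $f(v)\le c(v)$. Let $P,P'$ be independent paths from it, and let $S$ be a modulator with $w(S)\le W$. Then
$$\mathbb E|P\cap S|=f(S)\le q,\qquad w(D)\ge(W/q)f(D)\ \text{ for every set }D.\tag{1}$$
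A *segment* of $P$ is a maximal subpath avoiding $S$. By (1), the expected number of segments is at most $2q$.

**Lemma 5.1.** *The sets $P\setminus S$ and $P'\setminus S$ touch with probability at most $\zeta:=1/(2r^2)$. Moreover, $\zeta\le\rho\theta/2\le\kappa/4$.*

*Proof.* Root a tree decomposition of $G-S$ of width at most $t$. The bags meeting a segment form a subtree, which has a top bag. If two segments touch, their subtrees intersect, so one segment meets the top bag of the other.

The top bags of the segments of $P$ contain at most $2q(t+1)$ vertices in expectation. Each of these lies on $P'$ with probability at most $1/m$. By symmetry, the touching probability is at most $4q(t+1)/m=\zeta$. The remaining inequalities follow from $\zeta\le1/r\le\alpha/40$ and the definitions. ∎

**Lemma 5.2.** *Given the flow, one can compute in time $n^{O(q^5)}$ a family $\mathcal D$ of vertex sets with the following property. For every modulator $S$ with $w(S)\le W$, some $D\in\mathcal D$ satisfies*
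$$w(D\cap S)\ge\alpha W/2\quad\text{and}\quad w(D\setminus S)\le w(D\cap S)/q.$$

*Proof.* Call a vertex *popular* if it touches $P$ with probability at least $\theta$. Let $f'(v)\le f(v)$ be the probability that $v$ is the first popular vertex on $P$. The family $\mathcal D$ contains the set
$$D_0=\{v:f'(v)\ge\kappa\,w(v)/(16W)\},$$
together with all sets obtained as follows.

1. Choose paths $P_1,\dots,P_r$ from the support and a set $Q\subseteq\bigcup_iP_i$ with $|Q|\le4rq$.
2. Let $Y$ consist of the vertices outside $\bigcup_iP_i$ that have a neighbor in $P_i\setminus Q$ for at least $t+1$ indices $i$.
3. Choose $E\subseteq Y$ with $|E|\le5trq$, and take $Q\cup(Y\setminus E)$.

There are $n^{O(rq)}=n^{O(q^5)}$ choices.

Now fix $S$. If $P$ and $P'$ touch, then either their parts outside $S$ touch, or one of them contains a vertex of $S$ that touches the other. The probability that $P$ contains an unpopular vertex of $S$ touching $P'$ is at most $f(S)\theta\le\kappa/8$. Lemmas 3.3 and 5.1 therefore give
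$$\kappa\le\kappa/4+2\bigl(\kappa/8+f'(V(G))\bigr),$$
so $f'(V(G))\ge\kappa/4$. We distinguish two cases.

*Case 1: $f'(V(G)\setminus S)\le\rho$.* Then $f'(S)\ge\kappa/8$. The definition of $D_0$ gives $f'(S\setminus D_0)\le\kappa/16$, so $f(D_0\cap S)\ge f'(D_0\cap S)\ge\kappa/16$. By (1),
$$w(D_0\cap S)\ge\frac{\kappa W}{16q}\ge\frac{\alpha W}{2}.$$
On the other hand, the definition of $D_0$ also gives
$$w(D_0\setminus S)\le\frac{16W\rho}{\kappa}=\frac{\kappa W}{16q^2}.$$
Thus $D_0$ has the required properties.

*Case 2: $f'(V(G)\setminus S)>\rho$.* With probability more than $\rho$, the path $P$ has a popular vertex outside $S$. Hence $P\setminus S$ touches $P'$ with probability at least $\rho\theta$. By Lemma 5.1, it touches $P'\cap S$ with probability at least $\rho\theta/2$. Writing $a(v)$ for the probability that $v$ touches $P\setminus S$, we obtain
$$\sum_{v\in S}f(v)a(v)\ge\rho\theta/2.$$
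Let $A=\{v\in S:a(v)\ge\alpha\}$. The vertices of $S\setminus A$ contribute at most $q\alpha=\rho\theta/4$ to this sum. Therefore $f(A)\ge\rho\theta/4$.

Sample $P_1,\dots,P_r$ independently from the flow. Call $v\in A$ *missed* if it touches at most $t$ of the sets $P_i\setminus S$. The number it touches is binomial with mean at least $40(t+1)$. By Chebyshev's inequality, it is missed with probability at most $1/10$. Consider three events:

- The missed vertices have load more than $f(A)/2$. By Markov's inequality, this has probability at most $1/5$.
- We have $\sum_i|P_i\cap S|>4rq$. By (1), this has probability at most $1/4$.
- Two of the sets $P_i\setminus S$ touch. By Lemma 5.1, this has probability at most $1/4$.

Fix an outcome in which none of them occurs, and put $Q=S\cap\bigcup_iP_i$. The paths have $s\le5rq$ segments in total, and these are pairwise disjoint.

Contract the segments in $G-S$. The resulting bipartite graph between $Y\setminus S$ and the segments has treewidth at most $t$. Counting its edges gives
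$$(t+1)|Y\setminus S|\le t\bigl(|Y\setminus S|+s\bigr),$$
so $|Y\setminus S|\le5trq$. Hence $E=Y\setminus S$ is one of our choices, and $D=Q\cup(Y\cap S)$ belongs to $\mathcal D$.

This set lies in $S$ and contains every vertex of $A$ that is not missed. By (1), $w(D)\ge(W/q)\rho\theta/8=\alpha W/2$. ∎

### 5.2 Putting everything together

*Proof of Theorem 5.* Take $q=\lceil C\log n/\eta\rceil$ for a sufficiently large constant $C$. For each $W\in\{1,\dots,w(V(G))\}$, run the following branching procedure, starting with $X_0=\emptyset$.

Apply Lemma 3.2 to $G-X_0$ with capacities $c$.

- If it returns a separator $Z$, put $B=\{v\in Z:c(v)=1/m\}$ and list the pair $(X_0\cup(Z\setminus B),B)$.
- If it returns a flow, apply Lemma 5.2 to $G-X_0$ and recurse with $X_0\cup D$ for each $D\in\mathcal D$.

Abandon branches of depth greater than $2/\alpha$. The running time is $n^{O(q^9)}$. Every listed pair gives a balanced separator with $|B|=O(m\log n)$, which proves statement 1.

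For statement 2, consider $W=w(S)$. The set $S\setminus X_0$ is always a modulator of $G-X_0$ of weight at most $W$. Follow the branches that Lemma 5.2 provides for it. Each removes weight at least $\alpha W/2$ from $S$, so a separator is returned at depth at most $2/\alpha$. At that point,
$$w(X_0\setminus S)\le w(X_0\cap S)/q\le W/q,$$
and
$$w(Z\setminus B)=(W/q)\,c(Z\setminus B)=O(W\log n/q).$$
For large $C$, the sum of these bounds is at most $\eta W$. ∎

## 6 Dynamic programming

This section treats Weighted $(t,\phi)$-Deletion and Steiner Tree together. A deletion set *keeps* the vertices outside it, whereas a Steiner set *keeps* the vertices inside it.

For deletion, put $U_0=V(G)$ and $L_0=\emptyset$. For Steiner Tree, fix a terminal $z$ and put $U_0=V(G)\setminus\{z\}$ and $L_0=\{z\}$. We always keep $z$ and regard solutions as subsets of $U_0$.

A *move* on $U$ is a pair $(Z,R_0)$, where $Z$ is a balanced separator of $G[U]$ and $R_0\subseteq Z$ is the part placed in the solution. Let $K\subseteq Z$ be the part that is kept. The *width* of the move is $|K|$ for deletion, and the number of components of $G[K]$ for Steiner Tree.

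Suppose an algorithm lists moves for each nonempty $U$. Define a family $\mathcal R(U)$ recursively. It contains $\emptyset$ and every set $R_0\cup R_1\cup\dots\cup R_k$, where $(Z,R_0)$ is a listed move, $C_1,\dots,C_k$ are the components of $G[U]-Z$, and $R_i\in\mathcal R(C_i)$.

**Lemma 6.1.** *Let $S\subseteq U_0$. Suppose that whenever $S\cap U\ne\emptyset$, some listed move on $U$ satisfies $S\cap Z\subseteq R_0$ and $w(R_0\setminus S)\le\eta\,w(S\cap U)$. Then $\mathcal R(U_0)$ contains a superset of $S$ of weight at most $(1+J\eta)w(S)$.*

*Proof.* We show by induction on $j$ that if $|U|<2^j$, then $\mathcal R(U)$ contains a superset of $S\cap U$ of weight at most $(1+j\eta)w(S\cap U)$. If $S\cap U=\emptyset$, take $\emptyset$. Otherwise use the promised move and apply induction to its components. The move adds weight at most $\eta\,w(S\cap U)$, and the components together add at most $(j-1)\eta\,w(S\cap U)$. ∎

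**Lemma 6.2.** *Suppose that at most $M$ moves, each of width at most $\beta\ge1$, are listed for each $U$, in time $(Mn)^{O(1)}$. If $\mathcal R(U_0)$ contains a solution, then one can find a solution of no greater weight in time $(Mn)^{O(J)}n^{O(\beta J)}$.*

*Proof.* A recursive call receives disjoint sets $U$ and $L$. Here $L$ consists of $L_0$ and the kept parts of the enclosing moves. For $R\subseteq U$, let $A(R)$ be the part of $U$ that it keeps.

Call $R,R'\subseteq U$ *interchangeable over $L$* if the following holds. For every $O\subseteq V(G)\setminus(U\cup L)$ with no neighbor in $U$, the set $A(R)\cup L\cup O$ is the kept set of a solution exactly when $A(R')\cup L\cup O$ is.

*Signatures.* We assign each $R$ a polynomial-time computable signature so that equal signatures imply interchangeability.

- For deletion, the signature is $\bot$ if $G[A(R)\cup L]$ has treewidth greater than $t$. Otherwise it is the graph given by Lemma 3.4.
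- For Steiner Tree, the signature is $\bot$ if some terminal of $U$ is not joined to $L$ in $G[A(R)\cup L]$. Otherwise it records how $G[A(R)\cup L]$ groups the components of $G[L]$, and which groups are joined to a terminal of $U$.

A set with signature $\bot$ extends to no solution of the form above. Every other signature determines feasibility for every $O$, because $O$ has no neighbor in $U$.

For deletion, $|L|\le\beta J$. For Steiner Tree, $G[L]$ has at most $\beta J+1$ components. In both cases there are $n^{O(\beta J)}$ signatures. To *prune* a family, retain one lightest set for each signature.

*The recursion.* The call $(U,L)$ returns a table of subsets of $U$. For each listed move, compute the tables for $(C_i,L\cup K)$. Combine them one component at a time by forming all pairwise unions and pruning over $L\cup K$. Add $R_0$ to each resulting set. Finally, collect these sets over all moves, include $\emptyset$, and prune over $L$.

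We claim that each $R\in\mathcal R(U)$ is interchangeable over $L$ with a set in the table of no greater weight. By induction, each part $R_i$ has such a replacement over $L\cup K$. Replacing it preserves the class of the whole set over $L$: the kept vertices of the other components have no neighbor in $C_i$, so they may be added to $O$. The same argument applies to the unions of components formed during the combination. Pruning preserves classes and never increases the least weight in a class. This proves the claim.

At $(U_0,L_0)$, taking $O=\emptyset$ shows that the lightest solution in the table is as required. The recursion has depth at most $J$, and each call makes at most $Mn$ further calls, which gives the running time. ∎

## 7 Quasipolynomial-time approximation schemes

Apply Lemma 3.1 and set $\eta=\varepsilon/J$. The number $b$ in Theorem 4 is then $O(h^2\log^2n/\varepsilon)$.

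*Proof of Theorem 1.* A recursive call receives a set $U$ and lists on $U$. If $G[U]$ has a valid labeling, it returns $\emptyset$. This can be tested by trying every label at one vertex of each component, since that label determines all others in the component.

Otherwise, apply Theorem 4 to $G[U]$. Enumerate every listed pair $(X,T)$, every $Q\subseteq T$ with $|Q|\le b$, and every valid labeling $\sigma$ of $G[T\setminus Q]$. This graph has at most $h^2(b+1)$ components, so there are at most $|\Sigma|^{h^2(b+1)}$ labelings.

For each vertex $v\in U\setminus(X\cup T)$, restrict its list to the labels that equal $\pi_{uv}(\sigma(u))$ for every neighbor $u\in T\setminus Q$. Recursively solve each component $C$ of $G[U]-X-T$ with these lists, obtaining a set $R_C$. Form the candidate
$$X\cup Q\cup\bigcup_CR_C.$$
Return a lightest candidate, counting $U$ itself as one. Every candidate is a solution, because the labelings of the sets $C\setminus R_C$ are compatible with $\sigma$ and there are no edges between components.

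We prove by induction that the ratio is at most $1+j\eta$ when $|U|<2^j$. Let $S$ be an optimum for the call. If $S=\emptyset$, the call returns $\emptyset$. Otherwise, statement 1 of Theorem 4 gives a pair with $w(X)\le\eta\,w(S)$ and $|T\cap S|\le b$. Consider the branch with $Q=T\cap S$ in which $\sigma$ is the restriction of a valid labeling of $G[U]-S$. Each $S\cap C$ solves its subinstance, so this candidate has weight at most
$$\eta\,w(S)+w(Q)+(1+(j-1)\eta)\sum_Cw(S\cap C)\le(1+j\eta)w(S).$$
Taking $j=J$ gives the ratio $1+\varepsilon$.

The depth is at most $J$, and each call makes $(n|\Sigma|)^{O(h^2b)}$ further calls. The total time is $(n|\Sigma|)^{O(h^4\log^3n/\varepsilon)}$. ∎

*Proof of Theorem 2.* For each $U$, apply Theorem 5 to $G[U]$. For every listed pair $(X,B)$ and every $B'\subseteq B$, list the move $(X\cup B,\ X\cup B')$. Its width is at most $|B|\le(\log n/\varepsilon)^{O(1)}$.

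Let $S$ be an optimum. For every $U$, the set $S\cap U$ is a modulator of $G[U]$. Theorem 5, with the choice $B'=B\cap S$, verifies the hypothesis of Lemma 6.1. Hence $\mathcal R(V(G))$ contains a superset of $S$ of weight at most $(1+\varepsilon)w(S)$. This superset is a solution because $\phi$ is hereditary. Lemma 6.2 finds a solution at least as light in time $n^{(\log n/\varepsilon)^{O(1)}}$. ∎

*Proof of Theorem 3.* For each $U$, apply Theorem 4 to $G[U]$. For every listed pair $(X,T)$ and every $Q\subseteq X$ with $|Q|\le b$, list the move $(X\cup T,\ T\cup Q)$. There are $n^{O(b)}$ moves, each of width at most $h^2+b$.

Let $S\subseteq U_0$ be an optimum. Statement 2 of Theorem 4, applied to $S\cap U$ with the choice $Q=X\cap S$, verifies the hypothesis of Lemma 6.1. Thus $\mathcal R(U_0)$ contains a solution of weight at most $(1+\varepsilon)w(S)$. Lemma 6.2 finds one at least as light in time $n^{O(h^2\log^3n/\varepsilon)}$. ∎
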